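\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\hR}{\widehat{\mathbb{R}}}
\newcommand{\hC}{\widehat{\mathbb{C}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}

\title{Analyticity and phase transitions of the Harish-Chandra--Itzykson--Zuber free energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all real singularities of the large $N$ free energy of the Harish-Chandra--Itzykson--Zuber integral, for spectra made of finitely many atoms and bands, with densities that are positive inside the bands and vanish no faster than a square root at the edges. When both spectra are connected, the free energy is real analytic on the whole line. In general, each pair of spectral gaps with the same mass to their left produces one critical coupling in $(0,\infty)$, and the free energy is analytic at every other positive coupling. All these transitions are of third order. The proof treats Matytsin's variational problem as a one-dimensional mean field planning problem. A relative form of displacement convexity bounds the density from below, and this bound controls the conformal modulus of the spectral curve.
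\end{abstract}

\noindent\textit{\small MSC: 60B20, 82B26, 35Q89, 35R35.}\\
\textit{\small Keywords: spherical integrals; displacement convexity; planning problem; complex Burgers equation; third order phase transition; method of continuity.}

\tableofcontents

\section{Introduction}

This paper locates the phase transitions of the Harish-Chandra--Itzykson--Zuber (HCIZ) integral. Let $A_N,B_N$ be Hermitian $N\times N$ matrices of uniformly bounded norm, whose spectral distributions converge to $\mu$ and $\nu$. We study the free energy
\begin{equation}\tag{HCIZ}
I(\theta)=\lim_{N\to\infty}\frac1{N^2}\log\int_{U(N)}e^{\theta N\operatorname{Tr}(A_NUB_NU^*)}\,dU
\end{equation}
as a function of the real coupling $\theta$. For $\theta>0$ and $\lambda=1/\theta$, it is governed by the mean field planning problem
\begin{equation}\tag{MFGP}\label{MFGP}
\begin{cases}
-u_t+\frac12u_x^2=\frac{\pi^2\lambda^2}{2}m^2 & (x,t)\in\R\times(0,1),\\
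m_t-(mu_x)_x=0 & (x,t)\in\R\times(0,1),\\
m(\cdot,0)=\mu,\quad m(\cdot,1)=\nu.
\end{cases}
\end{equation}
We show that the singularities of $I$ have a single cause: the mass in \eqref{MFGP} separates into parts that travel independently.

The integral goes back to Harish-Chandra \cite{HC} and to Itzykson and Zuber \cite{IZ}. Its relation to \eqref{MFGP} was found by Matytsin \cite{Ma}, and was proved by Guionnet and Zeitouni \cite{GZ} and Guionnet \cite{Gu}.

For small $|\theta|$, the function $I$ is well understood. Collins, Guionnet and Maurel-Segala \cite{CGM} proved that it is analytic near the origin, its Taylor coefficients count monotone Hurwitz covers \cite{GGN}, and the expansion in $1/N$ was obtained in \cite{GN,No}. The question of phase transitions at finite coupling dates from the work of Douglas and Kazakov \cite{DoK} and Gross and Matytsin \cite{GM} on two-dimensional Yang--Mills theory; see \cite{ZZ,BBMP} for the HCIZ integral itself. As far as we know, it has been answered only in exactly solvable cases. For example, there is no transition for two semicircle laws \cite{BBMP}, while a transition occurs for two measures with two atoms each and matching weights \cite{DKV,DeK}.

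Our first theorem excludes transitions for connected spectra. Assumption (N), stated in Section \ref{SecAssumptions}, allows finitely many isolated atoms and finitely many bands $[\alpha,\beta]$, with density comparable to $(x-\alpha)^p(\beta-x)^q$ on each band, where $p,q\in(-1,\frac12]$.

\begin{thm}\label{ThmConnected}
Let $\mu,\nu$ be compactly supported probability measures. Then $I$ is real analytic on $\R$ in each of the following cases:
\begin{enumerate}[label=(\roman*)]
\item Assumption (N) holds, and both supports are connected.
\item The support of $\mu$ is an interval on which $\mu\geq c_0\,dx$ for some $c_0>0$, and $\nu$ is arbitrary.
\end{enumerate}
\end{thm}

The second theorem gives the phase diagram in the presence of gaps. We call $a\in(0,1)$ a \emph{common gap} if each of $\mu$ and $\nu$ has a gap in its support with mass $a$ to the left of it. The set of common gaps is denoted by $\cC$.

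\begin{thm}\label{ThmGaps}
Assume that (N) holds. Then there are numbers $\theta_c(a)\in(0,\infty)$, $a\in\cC$, such that $I$ is analytic at $\theta>0$ if and only if
\[\theta\notin\{\theta_c(a):a\in\cC\}.\]
They are characterized as follows. Transport the leftmost mass $a$ and the remaining mass $1-a$ separately, each according to \eqref{MFGP}. Then the two parts remain ordered at all times if and only if $\theta\geq\theta_c(a)$.
\end{thm}

Negative couplings reduce to positive ones by reflecting $\nu$. Thus, under (N), $I$ is analytic on $\R$ exactly when no gap of $\mu$ with mass $a$ to its left is matched by a gap of $\nu$ with mass $a$ or $1-a$ to its left. If each measure has two atoms, with weights $a$ and $1-a$ in that order, at distances $d_0$ and $d_1$ respectively, the characterization gives $\theta_c(a)=(\sqrt a+\sqrt{1-a})^2/(d_0d_1)$. This is the critical separation of \cite{DeK}.

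The last theorem says that every transition is of third order.

\begin{thm}\label{ThmOrder}
Assume that (N) holds, and let $\theta_0=\theta_c(a)$ for some $a\in\cC$. There exist $C>0$ and a function $I_0$, analytic near $\theta_0$, such that, for $\theta$ near $\theta_0$,
\[C^{-1}(\theta_0-\theta)_+^3\leq I_0(\theta)-I(\theta)\leq C(\theta_0-\theta)_+^3.\]
\end{thm}

These statements concern the limit $I$, not its corrections in $1/N$. Apart from Theorem \ref{ThmConnected}(ii), we make no claim about densities that vanish inside a band, or faster than a square root at an edge.

Our starting point is the work of Mimikos-Stamatopoulos and Mu\~noz \cite{MM} on one-dimensional mean field games on the torus. Extending \cite{GS}, they use the convexity in time of $\int h(m)$ for every convex $h$, negative powers included. It follows that the density cannot vanish, so the system stays elliptic and the method of continuity applies. On the line, the free boundary destroys this convexity: along a semicircular solution, $\int_{\{m>0\}}m^{-1}$ is concave. We recover it by measuring the density against a second solution, rather than against constants. The resulting lower bound degenerates at the edges, and does not give uniform ellipticity. It does control $\int m^{-1}$, and this quantity bounds the conformal modulus of the region $\{m>0\}$. We therefore run the method of continuity for the conformal structure.

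Section \ref{SecAssumptions} lists the assumptions and the results we quote. Section \ref{SecDisplacement} contains the convexity formulas and the bounds on the density. The spectral curve is studied in Section \ref{SecCurve}, and Theorem \ref{ThmConnected} is proved in Section \ref{SecExistence}. Section \ref{SecGaps} describes how the mass splits, and Section \ref{SecOrder} completes the proofs of Theorems \ref{ThmGaps} and \ref{ThmOrder}.

Several ingredients have antecedents. The equation for the trajectories, and its use near the free boundary, are due to Cardaliaguet, Mu\~noz and Porretta \cite{CMP}; see also \cite{Mu}. The comparison of densities in Proposition \ref{PropConvexity}(i) is a continuum counterpart of the gap monotonicity of Aggarwal and Huang \cite{AH}. Our spectral curve is a parametrized form of Matytsin's functional equation, and appears at the level of formal series in \cite{ZJ}. The passage from such a curve to a solution of the complex Burgers equation follows \cite{Bi,KO}, and a related deformation of the curve was used by Huang \cite{Hu}.

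\subsection*{Notation}
We write $\HH$ for the upper half-plane, $\hR=\R\cup\{\infty\}$, and $\hC=\mathbb C\cup\{\infty\}$. The convex hull of the support of $\mu$ is $H_\mu$, and $G_\mu(z)=\int(z-x)^{-1}d\mu(x)$. The quantile functions of $\mu$ and $\nu$ are $A$ and $B$, and $\|\cdot\|$ is the norm of $L^2(0,1)$. The quantile function of the semicircle law on $[-2,2]$ is $Q$. For an interval $J=(\alpha,\beta)\subset(0,1)$, we set $Q_J(a)=Q((a-\alpha)/|J|)$. The symbol $\asymp$ means that the ratio of two quantities is bounded above and below by positive constants. In particular, $Q_J'\asymp|J|^{-2/3}\dist(\cdot,\partial J)^{-1/3}$. Throughout, $\lambda=1/\theta$ and $c=\pi\lambda$.

\section{Assumptions and known results}\label{SecAssumptions}

The measures $\mu,\nu$ are always compactly supported. Let $\cJ_A,\cJ_B\subset(0,1)$ be the sets of jumps of $A$ and $B$, so that $\cC=\cJ_A\cap\cJ_B$, and let $\cJ=\cJ_A\cup\cJ_B$.

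\begin{itemize}
\item[(N)] (Noncritical spectra) The set $\cJ_A$ is finite, $A$ is locally Lipschitz in $(0,1)\setminus\cJ_A$, and, for some $C_0>0$,
\[A'(a)\leq C_0\dist(a,\cJ_A\cup\{0,1\})^{-1/3}.\]
The same holds for $B$.
\item[(R)] (Regular spectra) $A$ and $B$ are absolutely continuous, and $A'/Q'$, $B'/Q'$ extend to smooth positive functions on $[0,1]$.
\end{itemize}
Assumption (R) is used only for approximation. It implies that the densities are H\"older continuous on $\R$, positive inside their supports, and comparable to a square root at the edges. Any bounded quantile function is an $L^2$ limit of regular ones whose ranges converge to its convex hull.

Let $\Sigma(\mu)=\iint\log|x-y|\,d\mu\,d\mu$, and define
\[S_\lambda(\mu,\nu)=\inf\int_0^1\!\!\int_\R\Big(\frac12mv^2+\frac{c^2}{6}m^3\Big)dx\,dt.\]
The infimum is over weakly continuous paths of probability measures from $\mu$ to $\nu$, with densities $m$, such that $m_t+(mv)_x=0$ in the sense of distributions.

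\begin{thm}[\cite{GZ,Gu}]\label{ThmGZ}
The limit $I(\theta)$ exists, and depends only on $\theta,\mu,\nu$. If $\theta>0$ and $\Sigma(\mu),\Sigma(\nu)>-\infty$, then
\[I(\theta)=-\theta S_\lambda(\mu,\nu)+\frac\theta2(\|A\|^2+\|B\|^2)-\frac12\log\theta-\frac12(\Sigma(\mu)+\Sigma(\nu))-\frac34.\]
\end{thm}

We also use that $I$ is analytic near $\theta=0$ \cite{CGM}. By H\"older's inequality, $I$ is convex in $\theta$. By the Cauchy--Schwarz inequality for the trace, it is continuous in $(A,B)\in L^2\times L^2$.

We work in the mass variable. Set
\[W(\tau)=\frac{c^2}{6\tau^2},\qquad P(\tau)=-W'(\tau)=\frac{c^2}{3\tau^3},\qquad \cA_J[Y]=\int_0^1\!\!\int_J\Big(\frac12Y_t^2+W(Y_a)\Big)da\,dt,\]
where $Y$ is nondecreasing in $a$, and $Y_a$ is its pointwise derivative. If $(m,v)$ has finite action and $Y(\cdot,t)$ is the quantile function of $m(\cdot,t)$, then $Y\in H^1((0,1);L^2)$, and $\cA_{(0,1)}[Y]$ is at most the action of $(m,v)$; see \cite[Thm.~8.3.1]{AGS}.

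An affine change of variables maps $J$ to $(0,1)$, replaces $\lambda$ by $\lambda|J|$, and divides the action by $|J|$. In this way, every definition and result stated on $(0,1)$ applies on $J$.

\section{Displacement convexity and estimates on the density}\label{SecDisplacement}

\begin{defn}
A \emph{classical flow} on $J=(\alpha,\beta)$ is a function $X\in C(\overline J\times[0,1])$, smooth in $J\times(0,1)$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\tau=X_a$ is positive and continuous in $J\times[0,1]$, and $m=1/\tau$, $v=X_t$ are bounded.
\item $X_{tt}=P_a$, where $P=P(\tau)$.
\item For $0<t<1$, the edges $L(t)=X(\alpha,t)$ and $R(t)=X(\beta,t)$ are smooth. As functions of $(x,t)=(X,t)$, both $m^2$ and $v$ are smooth up to the edges, where $m=0$ and $(m^2)_x\neq0$.
\end{enumerate}
\end{defn}

Condition (ii) is \eqref{MFGP}, with $v=-u_x$. By (iii), the quantities
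\[P_a=\tfrac{c^2}{2}(m^2)_x,\qquad \tau_t/\tau=v_x,\qquad \tau_{tt}/\tau=\tfrac{c^2}{2}(m^2)_{xx}\]
are bounded for $t$ in compact subsets of $(0,1)$. This justifies the differentiations under the integral sign below. Moreover, $P=0$ on $\partial J$, and
\begin{equation}\label{Edges}
L''=P_a(\alpha,\cdot)>0,\qquad R''=P_a(\beta,\cdot)<0.
\end{equation}
The basic examples are the semicircular flows
\begin{equation}\label{Semicircle}
\sqrt{s_0+s_1t(1-t)}\;Q_J(a),\qquad s_0,s_1>0,\quad s_1^2+4s_0s_1=\lambda^2|J|^2.
\end{equation}
Indeed, $\sigma(t)Q_J(a)$ satisfies (ii) exactly when $4\sigma^3\sigma''=-\lambda^2|J|^2$.

\begin{prop}\label{PropConvexity}
Let $X$ and $X^*$ be classical flows on $J$ and $J^*\subset J$, respectively.
\begin{enumerate}[label=(\roman*)]
\item The map $t\mapsto\int_{J^*}(\tau-\tau^*)_+\,da$ is continuous and convex on $[0,1]$.
\item One has $\displaystyle\frac{d^2}{dt^2}\int_JW(\tau)\,da=\int_J\big(W''(\tau)\tau_t^2+P_a^2\big)\,da$.
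\item If $J^*=J$, then $t\mapsto\int_J(X-X^*)_+^2\,da$ is convex on $[0,1]$.
\end{enumerate}
\end{prop}

\begin{proof}
The functions $U=\tau-\tau^*$ and $V=P^*-P$ have the same sign, and $U_{tt}+V_{aa}=0$. Kato's inequality, applied in each variable, gives
\[(U_+)_{tt}+(V_+)_{aa}\geq0\quad\text{in the sense of distributions in }J^*\times(0,1).\]
Since $0\leq V_+\leq P^*$, the function $V_+$ vanishes on $\partial J^*$. Hence, for $\chi_\epsilon=\min(1,\dist(\cdot,\partial J^*)/\epsilon)$, the term $\int\chi_\epsilon(V_+)_{aa}$ equals $-1/\epsilon$ times the sum of the values of $V_+$ at the two corners of $\chi_\epsilon$. It is nonpositive, so $\int\chi_\epsilon U_+$ is convex in $(0,1)$, and we let $\epsilon\to0$. The functions $\tau$ and $\tau^*$ are continuous in $t$, and so are their integrals over $J^*$. By Scheff\'e's lemma they are continuous with values in $L^1(J^*)$, which proves (i).

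For (ii), the second derivative equals $\int(W''\tau_t^2-PP_{aa})$, and we integrate by parts. For (iii), let $Z=X-X^*$. Since $P(\cdot)$ is decreasing,
\[\frac12\frac{d^2}{dt^2}\int Z_+^2\geq\int Z_+(P-P^*)_a=-\int_{\{Z>0\}}(\tau-\tau^*)(P-P^*)\geq0.\qedhere\]
\end{proof}

On the torus, taking $\tau^*$ constant in (i) and averaging over that constant gives the convexity used in \cite{MM}. Here the flows \eqref{Semicircle} play the role of the constants.

\begin{cor}\label{CorBounds}
Let $X$ be a classical flow on $J$ with regular data $A=X(\cdot,0)$, $B=X(\cdot,1)$.
\begin{enumerate}[label=(\roman*)]
\item $\tau\geq\sqrt{\lambda|J|t(1-t)}\,Q_J'$.
\item If $A',B'\leq MQ_{J^*}'$ on an interval $J^*\subset J$, then $\tau\leq\sqrt{M^2+\lambda}\,Q_{J^*}'$ on $J^*\times[0,1]$.
\item For $0<\epsilon<\frac12$, one has $\int_\epsilon^{1-\epsilon}\!\int_JP_a^2\leq C(\epsilon,\lambda,|J|)$.
\end{enumerate}
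\end{cor}

\begin{proof}
A nonnegative convex function that vanishes at $t=0$ and $t=1$ is zero. For (i), apply Proposition \ref{PropConvexity}(i) to the flow \eqref{Semicircle} and to $X$, in this order, and let $s_0\to0$. For (ii), apply it to $X$ and to the flow \eqref{Semicircle} on $J^*$ with $s_0=M^2$, noting that $s_1\leq\lambda$. For (iii), test Proposition \ref{PropConvexity}(ii) against a cutoff in time, and use (i).
\end{proof}

Classical flows minimize the action. The remainder in the next lemma will be needed in Section \ref{SecOrder}.

\begin{lem}\label{LemMin}
Let $X$ be a classical flow on $J$. Let $Y\in H^1((0,1);L^2(J))$ be nondecreasing in $a$, and equal to $X$ at $t=0,1$. Then, with $Z=X-Y$ and $Z_a=\tau-Y_a$,
\[\cA_J[Y]\geq\cA_J[X]+\frac12\int_0^1\!\!\int_J\big(Z_t^2+c^2m^4(Z_a)_+^2\big)\,da\,dt.\]
\end{lem}

\begin{proof}
Since $W''(\tau)=c^2\tau^{-4}$ is decreasing,
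\[\tfrac12Y_t^2+W(Y_a)\geq\tfrac12X_t^2+W(\tau)-X_tZ_t+PZ_a+\tfrac12Z_t^2+\tfrac12c^2m^4(Z_a)_+^2.\]
The singular part of the measure $dZ(\cdot,t)$ is nonpositive, and $P$ vanishes linearly on $\partial J$. Therefore $\int PZ_a\geq\int P\,dZ=-\int X_{tt}Z$. The linear terms are thus bounded below by $-\frac{d}{dt}\int X_tZ$, whose integral over $(0,1)$ is zero.
\end{proof}

\begin{lem}\label{LemSubgradient}
Let $X$ be a classical flow on $(0,1)$ with regular data $A,B$. Then
\[2\|X(\cdot,\tfrac12)\|^2-\tfrac12(\|A\|^2+\|B\|^2+\lambda)\]
is a subgradient of $I$ at $\theta$.
\end{lem}

\begin{proof}
Integration by parts shows that $E=\int_0^1(\frac12X_t^2-W(\tau))\,da$ is independent of $t$, and that
\[\frac{d^2}{dt^2}\|X\|^2=2\int(X_t^2-P\tau)=4E.\]
Hence $E=\|A\|^2+\|B\|^2-2\|X(\cdot,\frac12)\|^2$.

Let $K=\iint\frac12X_t^2$ and $V=\iint\frac{\pi^2}{6}\tau^{-2}$, so that $E=K-\lambda^2V$. For every $\theta'>0$ we have $\theta'S_{1/\theta'}\leq\theta'K+V/\theta'$, with equality at $\theta'=\theta$ by Lemma \ref{LemMin}. By Theorem \ref{ThmGZ}, the convex function $I$ is touched from below at $\theta$ by a smooth function of slope $\frac12(\|A\|^2+\|B\|^2-\lambda)-E$.
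\end{proof}

\section{Estimates on the spectral curve}\label{SecCurve}

\begin{defn}
A \emph{spectral pair} for $(\mu,\nu,\lambda)$ consists of disjoint closed arcs $K_0,K_1\subset\hR$, possibly reduced to points, and holomorphic functions $z:\hC\setminus K_1\to\mathbb C$ and $w:\hC\setminus K_0\to\mathbb C$, commuting with conjugation, such that:
\begin{enumerate}[label=(\roman*)]
\item $\im z>0>\im w$ in $\HH$;
\item $z(K_0)=H_\mu$ and $w(K_1)=H_\nu$;
\item $h_0=w-\lambda G_\mu(z)$ extends holomorphically across $K_0$, and $h_1=z-\lambda G_\nu(w)$ extends holomorphically across $K_1$.
\end{enumerate}
\end{defn}

By (i), $z$ is increasing on $\hR\setminus K_1$ and $w$ is decreasing on $\hR\setminus K_0$, with nonzero derivatives. Thus $G_\mu(z)$ and $G_\nu(w)$ are holomorphic in $\Omega=\hC\setminus(K_0\cup K_1)$. We call the two components of $\Omega\cap\hR$ the \emph{free arcs}.

If $\nu=\delta_y$, then $z=\zeta$, $w=y+\lambda G_\mu(\zeta)$ is a spectral pair. If $\mu=\delta_x$, then so is $z=x+\lambda G_\nu(1/\zeta)$, $w=1/\zeta$.

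After a real M\"obius change of the variable $\zeta$, we may assume that $0\in K_0\subset(-1,1)$ and $\infty\in K_1\subset\hR\setminus[-1,1]$. Nevanlinna's representation then reads
\begin{equation}\label{Nevanlinna}
z=z(0)+\int\frac{\zeta\,d\sigma_1(\eta)}{1-\eta\zeta},\qquad w=w(\infty)+\int\frac{d\sigma_0(\xi)}{\zeta-\xi},
\end{equation}
with nonzero positive measures $\sigma_0$ on $K_0$ and $\sigma_1$ on $1/K_1$. If neither $\mu$ nor $\nu$ is a point mass, we can further arrange that $K_0=1/K_1=[-r,r]$. We call $r\in(0,1)$ the \emph{modulus} of the pair. Finally, we set $F_t=(1-t)z+tw$.

\begin{lem}\label{LemZeros}
For $t\in(0,1)$ and $x\in\R$, the function $F_t-x$ has at most two zeros in $\Omega$, counted with multiplicity. In particular, $z'$ and $w'$ have no common zero in $\Omega$.
\end{lem}

\begin{proof}
The function $F_t$ is not constant, since otherwise $z$ would be holomorphic on $\hC$. By Hurwitz's theorem, it suffices to treat functions of the form \eqref{Nevanlinna} in which $\sigma_0$ and $\sigma_1$ consist of $d_0$ and $d_1$ atoms. Then $F_t$ is rational of degree $d_0+d_1$. It takes every real value between two consecutive poles in $K_0$, and between two consecutive poles in $K_1$. This accounts for all but two zeros.

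If $z'=w'=0$ at $\zeta\in\HH$, choose $t\in(0,1)$ so that $x=F_t(\zeta)$ is real. Then $\zeta$ and $\bar\zeta$ are both multiple zeros of $F_t-x$, which is impossible. On the free arcs, $z'\neq0$.
\end{proof}

We next show that spectral pairs can always be deformed.

\begin{prop}\label{PropIFT}
Assume that $(\mu,\nu,\lambda)$ has a spectral pair. Then so does $(\mu',\nu',\lambda')$, provided that $\lambda'$ is close to $\lambda$, and $\mu',\nu'$ are weakly close to $\mu,\nu$ and supported in small neighborhoods of $H_\mu,H_\nu$. These pairs can be chosen so that the unit circle separates $K_0$ from $K_1$, and so that, near the unit circle, they depend continuously on $(\mu',\nu',\lambda')$ and analytically on $\lambda'$.
\end{prop}

\begin{proof}
Fix $\varrho>1$ with $\{\varrho^{-1}\leq|\zeta|\leq\varrho\}\subset\Omega$. We work in the Banach algebra of Laurent series with $\sum|f_j|\varrho^{|j|}<\infty$, and denote by $[f]_{>0}$ and $[f]_{<0}$ the parts with positive and negative powers. The unknowns are a series $z$ in nonnegative powers, a series $w$ in nonpositive powers, and a number $\lambda_1$. The values $z(0)$ and $w(\infty)$ are frozen. The equations are
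\begin{equation}\label{System}
[w-\lambda'G_{\mu'}(z)]_{<0}=0,\qquad[z-\lambda_1G_{\nu'}(w)]_{>0}=0,\qquad z'(0)\text{ equals its given value}.
\end{equation}
Near the given pair, the left-hand sides are holomorphic in $(z,w,\lambda_1,\lambda')$, and continuous in $(\mu',\nu')$ together with their derivatives.

\emph{The linearization is invertible.} The operators $\dot z\mapsto[G_\mu'(z)\dot z]_{<0}$ and $\dot w\mapsto[G_\nu'(w)\dot w]_{>0}$ are compact, since they have finite rank when the symbols are replaced by Laurent polynomials. Hence the linearization is Fredholm of index zero. Let $(\dot z,\dot w,\dot\lambda_1)$ be in its kernel. Then
\[\dot h_0=\dot w-\lambda G_\mu'(z)\dot z\qquad\text{and}\qquad\dot h_1=\dot z-\lambda G_\nu'(w)\dot w-\dot\lambda_1G_\nu(w)\]
are holomorphic inside and outside the unit circle, respectively. Near the circle,
\[\omega:=\dot w\,dz-\dot z\,dw=\dot h_0\,dz-\dot z\,dh_0=\dot w\,dh_1-\dot h_1\,dw-\dot\lambda_1G_\nu(w)\,dw.\]
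The middle expression gives $\oint\omega=0$. Since $\oint G_\nu(w)\,dw=-2\pi i$, the last one gives $\dot\lambda_1=0$. Thus $\omega$ extends to a holomorphic one-form on $\hC$, and so $\omega=0$.

The formulas for $\dot h_0,\dot h_1$ extend $\dot w$ to $\hC\setminus K_0$ and $\dot z$ to $\hC\setminus K_1$. By Lemma \ref{LemZeros}, and because $z$ and $w$ are local coordinates near $K_0$ and $K_1$, the vector field
\[(\dot z/z')\,\partial_\zeta=(\dot w/w')\,\partial_\zeta\]
is holomorphic on $\hC$. It vanishes at $0$ and $\infty$, so it is a multiple of $\zeta\partial_\zeta$. Since $\dot z'(0)=0$, it is zero.

\emph{The solutions are spectral pairs.} The implicit function theorem now solves \eqref{System}, with the stated dependence on the parameters. The equations give $\oint w\,dz=2\pi i\lambda'$ and $\oint z\,dw=-2\pi i\lambda_1$, so $\lambda_1=\lambda'$. For real $\lambda'$, the solution has real coefficients by local uniqueness.

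The new $z$ is $C^1$-close to the old one on the closed unit disc. Hence $\im z/\im\zeta>0$ there, and $z((-1,1))\supset H_{\mu'}$. The analogous statements hold for $w$ outside the disc. Let $K_0$ and $K_1$ be the corresponding preimages of $H_{\mu'}$ and $H_{\nu'}$. Extend $w$ inside the disc as $\lambda'G_{\mu'}(z)+h_0$, and $z$ outside as $\lambda'G_{\nu'}(w)+h_1$. On the boundary of the upper half-disc, $\limsup\im w\leq0$, so $\im w<0$ inside by the maximum principle. The same argument applies to $z$.
\end{proof}

For regular data, a spectral pair produces a solution of \eqref{MFGP}.

\begin{prop}\label{PropFlow}
Assume that (R) holds, and that $(\mu,\nu,\lambda)$ has a spectral pair with modulus $r$. Then there is a classical flow $X$ on $(0,1)$ with data $A,B$, and the following statements hold.
\begin{enumerate}[label=(\roman*)]
\item If $\zeta$ lies on the free arc to the right of $K_0$, then $R(t)=F_t(\zeta)$ for $t=z'(\zeta)/(z'(\zeta)-w'(\zeta))$.
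\item With $F=F_{1/2}$, and integrating counterclockwise over any circle around $K_0$ that separates it from $K_1$,
\begin{equation}\label{Contour}
\|X(\cdot,\tfrac12)\|^2=\frac1{2\pi i\lambda}\oint F^2(w-z)\,dF.
\end{equation}
\item If $\phi$ is Lipschitz on $[0,1]^2$, with $\phi(\cdot,0)=0$ and $\phi(\cdot,1)=1$, then
\begin{equation}\label{Modulus}
\log\frac{r}{1-r}\leq\pi\int_0^1\!\!\int_0^1\Big(\frac{\tau^2}{c}\phi_t^2+\frac{c}{\tau^2}\phi_a^2\Big)da\,dt.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
By (R), $z$ and $w$ extend continuously from $\HH$ to $\HH\cup\hR$. Define
\[t(\zeta)=\frac{\im z}{\im z-\im w},\qquad\Phi(\zeta)=\big(F_{t(\zeta)}(\zeta),t(\zeta)\big)\in\R\times(0,1).\]
On the free arcs, $t$ extends continuously as $z'/(z'-w')$, so that $F_{t(\zeta)}'(\zeta)=0$ there. As $\zeta$ approaches $K_0$, Fatou's lemma and (R) give
\[-\frac{\im w}{\im z}=\lambda\int\frac{d\mu(x)}{|z-x|^2}+O(1)\to\infty,\]
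and so $t\to0$. Likewise, $t\to1$ at $K_1$. Thus $\Phi$ is continuous on $\HH\cup\hR$, and equals $(z,0)$ on $K_0$ and $(w,1)$ on $K_1$.

For $0<t<1$, each preimage of $(x,t)$ accounts for two zeros of $F_t-x$: either a conjugate pair or a real double zero. By Lemma \ref{LemZeros}, $\Phi$ is injective. Moreover, at $t=t(\zeta)$, we have $F_t'\neq0$ in $\HH$ and $F_t''\neq0$ on the free arcs. Differentiating $F_{t(\zeta)}'(\zeta)=0$ along these arcs shows that $t'(\zeta)\neq0$. Therefore $\Phi$ is a homeomorphism onto a region $\{L(t)\leq x\leq R(t),\ 0\leq t\leq1\}$, where $L,R$ are analytic in $(0,1)$, and (i) holds.

Inside this region, $\zeta=\Phi^{-1}(x,t)$ is a simple root of $F_t(\zeta)=x$. Hence it is analytic, and $\zeta_t+(w-z)\zeta_x=0$. Define real functions $m,v$ by $w-z=v-icm$. They are continuous on the closed region, and $f=w-z$ solves $f_t+ff_x=0$, that is,
\[m_t+(mv)_x=0,\qquad v_t+vv_x=c^2mm_x.\]
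The function $m$ is positive between the edges and vanishes on them. By the conditions on $h_0$ and $h_1$, it equals the densities of $\mu$ and $\nu$ at $t=0$ and $t=1$.

Near a point of the right free arc there is a local coordinate $y$, real on $\R$ and analytic in $(\zeta,t)$, such that $F_t=R(t)+y^2$. In the region, $y=\pm i\sqrt{R(t)-x}$. Since $f_y\neq0$, separating the even and odd parts of $f$ shows that $v$ is analytic, and that $m$ is $\sqrt{R(t)-x}$ times a positive analytic function. The left edge is treated in the same way. The quantile functions $X(\cdot,t)$ of $m(\cdot,t)$ therefore form a classical flow.

The curve $\{t(\zeta)=\frac12\}$ and its conjugate form a loop in $\Omega$ around $K_0$. The integral in \eqref{Contour} over this loop equals $2ic\int x^2m(x,\frac12)\,dx$, which proves (ii).

In the variables $(a,t)$, the equation for $\zeta$ becomes $\zeta_t=ic\tau^{-2}\zeta_a$. Hence the integral in \eqref{Modulus} is the Dirichlet integral of $\phi$, as a function of $\zeta\in\HH$. For $1/r-1<s<1$, the half-circle $|\zeta-1|=s$ joins $K_0$ to $K_1$. By the Cauchy--Schwarz inequality, the integral of $|\nabla\phi|^2$ over it is at least $1/(\pi s)$. Integrating in $s$ proves (iii).
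\end{proof}

The only way a family of spectral pairs can degenerate is through its modulus.

\begin{lem}\label{LemCompact}
Let $(\mu_k,\nu_k,\lambda_k)$ have spectral pairs with moduli $r_k$, where $\sup_kr_k<1$. Assume that $\lambda_k\to\lambda>0$, that $\mu_k\to\mu$ and $\nu_k\to\nu$ weakly, and that $H_{\mu_k},H_{\nu_k}$ converge to the nondegenerate intervals $H_\mu,H_\nu$. Then $(\mu,\nu,\lambda)$ has a spectral pair.
\end{lem}

\begin{proof}
For a pair with modulus $r$, \eqref{Nevanlinna} and the identity $\oint w\,dz=2\pi i\lambda$ give
\begin{equation}\label{Masses}
|H_\mu|=\int\frac{2r\,d\sigma_1(\eta)}{1-r^2\eta^2},\qquad|H_\nu|=\int\frac{2r\,d\sigma_0(\xi)}{1-r^2\xi^2},\qquad\lambda=\iint\frac{d\sigma_0(\xi)\,d\sigma_1(\eta)}{(1-\xi\eta)^2}.
\end{equation}
Along the sequence, the ratio and the product of the masses of $\sigma_0$ and $\sigma_1$ are thus bounded above and below. Also, $z(0)\in H_{\mu_k}$ and $w(\infty)\in H_{\nu_k}$. We may therefore pass to the limit in \eqref{Nevanlinna} along a subsequence, with nonzero limit measures. The convergence is uniform on the unit circle, so the conditions on $h_0$ and $h_1$ are preserved.
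\end{proof}

\section{Existence of solutions and analyticity}\label{SecExistence}

\begin{prop}\label{PropExistence}
Under (R), for every $\lambda>0$ there exist a spectral pair and a unique classical flow with data $A,B$.
\end{prop}

\begin{proof}
The set of $\lambda$ for which a pair exists is open, by Proposition \ref{PropIFT}. Applying that proposition at $(\delta_0,\delta_0,1)$ gives pairs for the dilations of $\mu,\nu$ by a small factor $\epsilon$. Dividing them by $\epsilon$ gives pairs for $(\mu,\nu,\epsilon^{-2})$. So the set contains all large $\lambda$.

By Corollary \ref{CorBounds}(ii), the associated flows satisfy $\tau\leq CQ'$, locally uniformly in $\lambda$. Since $Q'\in L^2$, inequality \eqref{Modulus} with $\phi=t$ keeps the modulus away from $1$. The set is therefore closed in $(0,\infty)$, by Lemma \ref{LemCompact}. Uniqueness of the flow follows from Proposition \ref{PropConvexity}(iii).
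\end{proof}

By Proposition \ref{PropConvexity}(iii), the map from regular data to flows extends by continuity to all bounded quantile functions. We denote the extension by $X^\lambda[A,B]\in C([0,1];L^2)$, and call it the \emph{flow}. It preserves order, and it commutes with the addition of affine functions of $t$. Consequently, it is a contraction in $L^\infty$. On any interval $J$,
\begin{equation}\label{Scaling}
X^\lambda[A,B]=\sqrt\lambda\,X^1\big[A/\sqrt\lambda,B/\sqrt\lambda\big],\qquad X^\lambda[0,0]=\sqrt{\lambda|J|t(1-t)}\,Q_J.
\end{equation}
In particular, the flow is continuous in $\lambda$. Subgradients pass to the limit, so Lemma \ref{LemSubgradient} shows that $I\in C^1(0,\infty)$ for all data, with
\begin{equation}\label{Derivative}
I'(\theta)=2\|X^\lambda(\cdot,\tfrac12)\|^2-\tfrac12(\|A\|^2+\|B\|^2+\lambda).
\end{equation}

\begin{prop}\label{PropAnalytic}
If $(\mu,\nu,\lambda)$ has a spectral pair, then $I$ is analytic at $\theta=1/\lambda$.
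\end{prop}

\begin{proof}
Approximate $\mu,\nu$ by regular measures $\mu_k,\nu_k$ with converging hulls. For $\lambda'$ near $\lambda$ and $k$ large, \eqref{Contour} holds on the unit circle for the pair that Proposition \ref{PropIFT} assigns to $(\mu_k,\nu_k,\lambda')$. Letting $k\to\infty$, it holds for $(\mu,\nu,\lambda')$. Its right-hand side is analytic in $\lambda'$, and we conclude by \eqref{Derivative}.
\end{proof}

Assume now that (N) holds. We fix an approximation by regular data. Let $\eta_k$ be a mollifier supported in $[-1/k,1/k]$, and set
\[A_k(0)=A(0^+),\qquad A_k'=\big(\eta_k*(dA/Q')+1/k\big)Q'.\]
Define $B_k$ in the same way, and let $X_k$ be the corresponding classical flows. The data converge in $L^2$, and their ranges converge.

Let $d(a)=\dist(a,\cJ\cup\{0,1\})$. Then $A_k',B_k'\leq Cd^{-1/3}$ on the set $\{\dist(\cdot,\cJ)>2/k\}$. Applying Corollary \ref{CorBounds}(ii) on each component of this set, we obtain
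\begin{equation}\label{LowerBound}
\tau_k\leq Cd^{-1/3}\quad\text{wherever }\dist(a,\cJ)\geq4/k,
\end{equation}
with $C$ independent of $k$ and locally uniform in $\lambda$. In particular, the $X_k$ are equicontinuous in $a$ near $0$ and $1$. Hence their edges converge uniformly on $[0,1]$ to $L=X(0^+,\cdot)$ and $R=X(1^-,\cdot)$, where $X=X^\lambda[A,B]$. By \eqref{Edges}, $L$ is convex and $R$ is concave.

To detect whether the mass separates, we introduce
\[\Lambda(a,t)=\int_0^a\big((1-t)A+tB-X(\cdot,t)\big).\]
For the classical flows, $(\Lambda_k)_{tt}=-P_k$. Hence $\Lambda\geq0$, and
\begin{equation}\label{Pressure}
\lim_{k\to\infty}\int_0^1t(1-t)P_k(a,t)\,dt=2\int_0^1\Lambda(a,t)\,dt.
\end{equation}
We say that $a\in\cJ$ is a \emph{splitting point} if $\Lambda(a,\cdot)\equiv0$.

\begin{prop}\label{PropNoSplit}
If (N) holds and there is no splitting point at $\lambda$, then $(\mu,\nu,\lambda)$ has a spectral pair.
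\end{prop}

\begin{proof}
We may assume that neither measure is a point mass. By Proposition \ref{PropExistence} and Lemma \ref{LemCompact}, it suffices to find test functions for which the right-hand side of \eqref{Modulus}, evaluated on $X_k$, stays bounded. If $\cJ$ is empty, we take $\phi=t$ and use \eqref{LowerBound}.

Otherwise, let $\cJ=\{a_1,\dots,a_n\}$. By Corollary \ref{CorBounds}(i), $t(1-t)P_k\leq C(t(1-t))^{-1/2}$, which is integrable. The limit in \eqref{Pressure} is positive at each $a_i$. So there is $\epsilon>0$ such that, for large $k$, we have $P_k(a_i,t)\geq\epsilon$ on a subset of $[\epsilon,1-\epsilon]$ of measure at least $2\epsilon$.

By Corollary \ref{CorBounds}(iii) and Chebyshev's inequality, this set has a subset $E_i$, of measure at least $\epsilon$, on which $\|(P_k)_a(\cdot,t)\|\leq C$. For $t\in E_i$, it follows that $P_k\geq\epsilon/2$, and thus $\tau_k\leq C$, in a fixed neighborhood of $a_i$.

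Let $\chi_1,\dots,\chi_n$ be a smooth partition of unity on $[0,1]$, such that the support of $\chi_i$ meets $\cJ$ only at $a_i$. Together with \eqref{LowerBound}, the previous bound gives $\int\chi_i^2\tau_k^2\,da\leq C$ for $t\in E_i$. We take
\[\phi(a,t)=\sum_i\chi_i(a)\,\frac{|E_i\cap[0,t]|}{|E_i|}.\]
Then $\iint\tau_k^2\phi_t^2\leq C$. The derivative $\phi_a$ is bounded and vanishes for $t\notin[\epsilon,1-\epsilon]$, so $\iint\tau_k^{-2}\phi_a^2\leq C$ by Corollary \ref{CorBounds}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmConnected}]
The function $I$ is analytic near $0$, and both hypotheses are invariant under reflection of $\nu$. So we only consider $\theta>0$. In case (i), $\cJ$ is empty, and Propositions \ref{PropNoSplit} and \ref{PropAnalytic} apply.

In case (ii), we may assume that neither measure is a point mass. For any spectral pair, the relation $w=\lambda G_\mu(z)+h_0$ and Stieltjes inversion give $\sigma_0\geq\lambda c_0\,d\xi$ on $[-r,r]$. By \eqref{Masses},
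\[|H_\nu|\geq2\lambda c_0\log\frac{1+r^2}{1-r^2}.\]
This keeps the modulus away from $1$. The continuity argument of Proposition \ref{PropExistence} then yields a pair for every $\lambda$, and Proposition \ref{PropAnalytic} applies again.
\end{proof}

\section{Spectra with gaps}\label{SecGaps}

Assumption (N) is in force from now on. A set $\cP\subset\cJ$ divides $(0,1)$ into intervals, which we call \emph{blocks}. The restrictions of $A$ and $B$ to each block satisfy (N). Let $X_\cP$ be the function that coincides on each block with the flow of the restricted data. Define $X_{\cP,k}$ in the same way, using on each block the approximation of Section \ref{SecExistence}. For $a\in\cP$, let
\[\gamma(a,t)=X_\cP(a^+,t)-X_\cP(a^-,t).\]
This is the signed distance between two adjacent blocks. The corresponding functions $\gamma_k$ converge to $\gamma$ uniformly in $t$.

\begin{lem}\label{LemSplit}
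The following are equivalent: (a) every point of $\cP$ is a splitting point; (b) $\gamma\geq0$ on $\cP\times[0,1]$; (c) $X=X_\cP$.
\end{lem}

\begin{proof}
Assume (c). Then (b) holds, since $X$ is nondecreasing in $a$. Also, (a) holds, since the mean of a flow over its own interval is affine in $t$.

For the converse implications, let $Z=X_k-X_{\cP,k}$. We integrate by parts on each block, as in Proposition \ref{PropConvexity}(iii). The pressure of $X_{\cP,k}$ vanishes at the endpoints of the blocks, so
\[\frac12\frac{d^2}{dt^2}\|Z\|^2\geq\sum_{a\in\cP}P_k(a,t)\gamma_k(a,t).\]
Since $\|Z\|\to0$ at $t=0$ and $t=1$, it follows that
\[\sup_t\|Z(\cdot,t)\|^2\leq o(1)+2\sum_{a\in\cP}\sup_t(-\gamma_k(a,t))_+\int_0^1t(1-t)P_k(a,t)\,dt.\]
Both factors in each term are bounded. The first tends to zero under (b), and the second does under (a), by \eqref{Pressure}.
\end{proof}

\begin{lem}\label{LemCommon}
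Let $\cP$ be the set of all splitting points at $\lambda$. Then each block of $\cP$ has a spectral pair, and $\cP\subset\cC$.
\end{lem}

\begin{proof}
By Lemma \ref{LemSplit}, $X=X_\cP$, so the function $\Lambda$ of each block is the restriction of $\Lambda$. The blocks thus have no splitting points, and Proposition \ref{PropNoSplit} applies to them.

Suppose that $a\in\cP\setminus\cC$. Reversing time if necessary, we may assume that $a\notin\cJ_A$, so that $A$ is Lipschitz near $a$. Consider the block to the left of $a$, with its pair $(z,w)$ and its right edge $R$. The Cauchy transform of its initial measure tends to $+\infty$ as its argument decreases to $A(a)$. Hence, as $\zeta$ approaches $K_0$ along the right free arc,
\[w\to+\infty,\qquad w'/z'\to-\infty,\qquad t=z'/(z'-w')\to0.\]
Proposition \ref{PropFlow}(i) holds for this block, by approximation and Proposition \ref{PropIFT}. Therefore
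\[R(t)=(1-t)z(\zeta)+tw(\zeta)\geq(1-t)A(a)+tw(\zeta).\]
On the other hand, the left edge $L$ of the next block is convex, so $L(t)\leq(1-t)A(a)+tB(a^+)$. This contradicts $R\leq L$.
\end{proof}

\begin{lem}\label{LemCritical}
Let $a\in\cP\cap\cC$, and let $\ell(t)>0$ be the affine function equal to the jump of $A$ at $a$ when $t=0$, and to that of $B$ when $t=1$. Then
\begin{equation}\label{GapBound}
\gamma(a,t)\geq\ell(t)-4\sqrt{\lambda t(1-t)}.
\end{equation}
Moreover, the function $\omega(\lambda)=\lambda^{-1/2}\max_t(-\gamma(a,t))$ tends to $-\infty$ as $\lambda\to0$, has a positive limit as $\lambda\to\infty$, and satisfies
\[\omega(\lambda')-\omega(\lambda)\asymp\lambda^{-1/2}-(\lambda')^{-1/2}\quad\text{for }\lambda<\lambda'.\]
\end{lem}

\begin{proof}
Let $J^-$ and $J^+$ be the blocks adjacent to $a$. On $J^\pm$, let $\widehat X$ be the flow with parameter $1$ and data
\[(A-A(a^\pm))/\sqrt\lambda,\qquad(B-B(a^\pm))/\sqrt\lambda.\]
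By \eqref{Scaling},
\[-\gamma(a,t)/\sqrt\lambda=e^\lambda(t)-\ell(t)/\sqrt\lambda,\qquad e^\lambda(t)=\widehat X(a^-,t)-\widehat X(a^+,t).\]
As $\lambda$ grows, the data increase to zero on $J^-$ and decrease to zero on $J^+$. The flow preserves order and is a contraction in $L^\infty$. Hence $e^\lambda$ is nondecreasing in $\lambda$, is Lipschitz in $\lambda^{-1/2}$, and converges uniformly to $2(\sqrt{|J^-|}+\sqrt{|J^+|})\sqrt{t(1-t)}$. All the claims follow.
\end{proof}

For $a\in\cC$, we apply the lemma with $\cP=\{a\}$, and define $1/\theta_c(a)$ to be the unique zero of $\omega$. By Lemmas \ref{LemSplit} and \ref{LemCommon},
\begin{equation}\label{SplitSet}
\text{the set of splitting points at }\theta\text{ is }\{a\in\cC:\theta_c(a)\leq\theta\}.
\end{equation}

\section{The order of the transitions}\label{SecOrder}

Let $\cP\subset\cC$. For each block $J$, let $I_J$ be the free energy of the normalized restrictions of $\mu$ and $\nu$ to that block. Define
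\[I_\cP(\theta)=\sum_J|J|^2I_J(\theta/|J|)-\frac12\Big(1-\sum_J|J|^2\Big)\Big(\log\theta+\frac32\Big)-\frac12\sum_J|J|^2\log|J|-\Gamma,\]
where
\[\Gamma=\sum_{J<J'}\int_J\int_{J'}\log\big(|A(a)-A(a')|\,|B(a)-B(a')|\big)\,da'\,da.\]
This constant is finite, because both measures have a gap at each point of $\cP$. The definition is chosen for the following reason. If the data are regular on each block, then Theorem \ref{ThmGZ}, applied to $(\mu,\nu)$ and to each block, together with Lemma \ref{LemMin}, gives
\begin{equation}\label{Excess}
I_\cP(\theta)-I(\theta)=\theta\Big(S_\lambda(\mu,\nu)-\sum_J\cA_J[X_\cP]\Big).
\end{equation}

\begin{prop}\label{PropCubic}
Let $\cP\subset\cC$, and let $\delta=\max_{\cP\times[0,1]}(-\gamma)_+$. There are $C,\delta_0>0$, locally uniform in $\lambda$, such that
\[C^{-1}\delta^3\leq I_\cP(\theta)-I(\theta)\leq C\delta^3\quad\text{whenever }\delta<\delta_0.\]
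\end{prop}

\begin{proof}
All the quantities involved are limits of those corresponding to $X_{\cP,k}$. It thus suffices to prove the estimate for $X_{\cP,k}$, with constants independent of large $k$. We write $X$ for this function, and use \eqref{Excess}.

By \eqref{GapBound}, there is $\epsilon>0$ such that $\gamma>0$ for $t\notin[2\epsilon,1-2\epsilon]$. By \eqref{LowerBound} and Corollary \ref{CorBounds}(i), applied on each block, there is a fixed $b_1\leq\epsilon^3$ such that
\begin{equation}\label{EdgeEstimates}
m(a\pm b,t)\asymp b^{1/3},\qquad|X(a\pm b,t)-X(a^\pm,t)|\asymp b^{2/3},\qquad\gamma_{tt}(a,t)\asymp1,
\end{equation}
for $a\in\cP$, $0<b\leq b_1$ and $t\in[\epsilon,1-\epsilon]$. The last estimate follows from \eqref{Edges}, since $P\asymp b$.

\emph{Upper bound.} Let $(m_J,v_J)$ be the density and velocity of the block $J$. The density $\sum m_J$, with momentum $\sum m_Jv_J$, is admissible for $S_\lambda(\mu,\nu)$. The kinetic energy is subadditive, so
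\[S_\lambda(\mu,\nu)-\sum_J\cA_J[X]\leq\frac{c^2}{6}\iint\Big[\Big(\sum_Jm_J\Big)^3-\sum_Jm_J^3\Big]dx\,dt.\]
If $\delta_0$ is small, only adjacent blocks overlap. By \eqref{EdgeEstimates}, they do so for a time of at most $C\delta^{1/2}$, on an interval of length at most $\delta$, where their densities are at most $C\delta^{1/2}$. The right-hand side is therefore at most $C\delta^3$.

\emph{Lower bound.} Let $Y$ be the quantile function of any admissible path of finite action, and let $Z=X-Y$. By Lemma \ref{LemMin},
\[\cA_{(0,1)}[Y]-\sum_J\cA_J[X]\geq\mathcal R:=\frac12\iint\big(Z_t^2+c^2m^4(Z_a)_+^2\big).\]
This settles the case $\delta=0$. For $\delta>0$, we must show that $\mathcal R\geq\delta^3/C$.

Choose $a\in\cP$ and $t_0$ with $\gamma(a,t_0)=-\delta$. Fix a smooth probability density $\eta$ supported in $[-1,1]$, and define
\[\Theta(b)=\int\big[Z(a-b,t_0+b^{1/3}y)-Z(a+b,t_0+b^{1/3}y)\big]\eta(y)\,dy.\]
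Since $Y$ is nondecreasing and $t_0$ minimizes $\gamma(a,\cdot)$, \eqref{EdgeEstimates} gives $\Theta(b)\geq\delta-Cb^{2/3}$. Hence $\Theta\geq\delta/2$ on $(0,2b_0)$, for some $b_0\asymp\delta^{3/2}$.

On each block, the singular part of $dZ(\cdot,t)$ is nonpositive. Using $m^2\asymp b^{2/3}$, we obtain, in the sense of distributions,
\[-\Theta'(b)\leq\frac Cb\sum_\pm\int_{|t-t_0|<b^{1/3}}\big(m^2(Z_a)_++|Z_t|\big)(a\pm b,t)\,dt.\]
By the Cauchy--Schwarz inequality, the integral of the right-hand side over $(b_0,b_1)$ is at most
\[C\mathcal R^{1/2}\Big(\int_{b_0}^{b_1}b^{-5/3}\,db\Big)^{1/2}\leq C\mathcal R^{1/2}\delta^{-1/2}.\]
Finally, $Z=0$ at $t=0$, so the average of $|\Theta|$ over $(b_1/2,b_1)$ is at most $C\mathcal R^{1/2}$. Altogether, $\delta/2\leq C\mathcal R^{1/2}\delta^{-1/2}$, as required.
\end{proof}

\begin{proof}[Proof of Theorems \ref{ThmGaps} and \ref{ThmOrder}]
The characterization of $\theta_c(a)$ is its definition in Section \ref{SecGaps}. Fix $\theta_0>0$, and let $\cP=\{a\in\cC:\theta_c(a)\leq\theta_0\}$. By \eqref{SplitSet} and Lemma \ref{LemCommon}, every block of $\cP$ has a spectral pair at $\theta_0$. By Proposition \ref{PropAnalytic}, $I_\cP$ is analytic near $\theta_0$. If $\cP$ is empty, then $I=I_\cP$, and we are done.

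Otherwise, let $\delta(\theta)$ be the overlap defined in Proposition \ref{PropCubic}, for this fixed $\cP$. By Lemma \ref{LemSplit} and \eqref{SplitSet}, $\delta(\theta)=0$ if and only if $\theta\geq\max_{a\in\cP}\theta_c(a)$.

If $\theta_0$ is not one of the numbers $\theta_c(a)$, then $\delta$ vanishes near $\theta_0$. Hence $I=I_\cP$ there, and $I$ is analytic at $\theta_0$.

If $\theta_0$ is one of these numbers, then $\delta$ vanishes exactly for $\theta\geq\theta_0$. Lemma \ref{LemCritical} then gives $\delta(\theta)\asymp\theta_0-\theta$ for $\theta$ slightly below $\theta_0$. Proposition \ref{PropCubic} now proves Theorem \ref{ThmOrder}, with $I_0=I_\cP$. In particular, $I$ agrees with an analytic function to the right of $\theta_0$, and differs from it to the left. So $I$ is not analytic at $\theta_0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AH} A. Aggarwal and J. Huang. Strong characterization for the Airy line ensemble. arXiv:2308.11908.
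\bibitem{AGS} L. Ambrosio, N. Gigli, and G. Savar\'e. \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}. Birkh\"auser, second edition, 2008.
\bibitem{Bi} P. Biane. On the free convolution with a semi-circular distribution. \emph{Indiana Univ. Math. J.}, 46, 1997.
\bibitem{BBMP} J. Bun, J.-P. Bouchaud, S. N. Majumdar, and M. Potters. Instanton approach to large $N$ Harish-Chandra--Itzykson--Zuber integrals. \emph{Phys. Rev. Lett.}, 113, 2014.
\bibitem{CMP} P. Cardaliaguet, S. Mu\~noz, and A. Porretta. Free boundary regularity and support propagation in mean field games and optimal transport. arXiv:2308.00314.
\bibitem{CGM} B. Collins, A. Guionnet, and E. Maurel-Segala. Asymptotics of unitary and orthogonal matrix integrals. \emph{Adv. Math.}, 222, 2009.
\bibitem{DKV} E. Daems, A. B. J. Kuijlaars, and W. Veys. Asymptotics of non-intersecting Brownian motions and a $4\times4$ Riemann--Hilbert problem. \emph{J. Approx. Theory}, 153, 2008.
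\bibitem{DeK} S. Delvaux and A. B. J. Kuijlaars. A phase transition for nonintersecting Brownian motions, and the Painlev\'e II equation. \emph{Int. Math. Res. Not.}, 2009.
\bibitem{DoK} M. R. Douglas and V. A. Kazakov. Large $N$ phase transition in continuum QCD$_2$. \emph{Phys. Lett. B}, 319, 1993.
\bibitem{GS} D. A. Gomes and T. Seneci. Displacement convexity for first-order mean-field games. \emph{Minimax Theory Appl.}, 3, 2018.
\bibitem{GGN} I. P. Goulden, M. Guay-Paquet, and J. Novak. Monotone Hurwitz numbers and the HCIZ integral. \emph{Ann. Math. Blaise Pascal}, 21, 2014.
\bibitem{GM} D. J. Gross and A. Matytsin. Some properties of large $N$ two-dimensional Yang--Mills theory. \emph{Nuclear Phys. B}, 437, 1995.
\bibitem{Gu} A. Guionnet. First order asymptotics of matrix integrals; a rigorous approach towards the understanding of matrix models. \emph{Comm. Math. Phys.}, 244, 2004.
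\bibitem{GN} A. Guionnet and J. Novak. Asymptotics of unitary multimatrix models: the Schwinger--Dyson lattice and topological recursion. \emph{J. Funct. Anal.}, 268, 2015.
\bibitem{GZ} A. Guionnet and O. Zeitouni. Large deviations asymptotics for spherical integrals. \emph{J. Funct. Anal.}, 188, 2002. Addendum, 216, 2004.
\bibitem{HC} Harish-Chandra. Differential operators on a semisimple Lie algebra. \emph{Amer. J. Math.}, 79, 1957.
\bibitem{Hu} J. Huang. Edge universality for nonintersecting Brownian bridges. arXiv:2011.01752.
\bibitem{IZ} C. Itzykson and J.-B. Zuber. The planar approximation. II. \emph{J. Math. Phys.}, 21, 1980.
\bibitem{KO} R. Kenyon and A. Okounkov. Limit shapes and the complex Burgers equation. \emph{Acta Math.}, 199, 2007.
\bibitem{Ma} A. Matytsin. On the large-$N$ limit of the Itzykson--Zuber integral. \emph{Nuclear Phys. B}, 411, 1994.
\bibitem{MM} N. Mimikos-Stamatopoulos and S. Mu\~noz. Regularity and long time behavior of one-dimensional first-order mean field games and the planning problem. arXiv preprint, 2022.
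\bibitem{Mu} S. Mu\~noz. Optimal regularity at the free boundary in one-dimensional first-order mean field games. arXiv:2605.06871.
\bibitem{No} J. Novak. On the complex asymptotics of the HCIZ and BGW integrals. arXiv:2006.04304.
\bibitem{ZJ} P. Zinn-Justin. HCIZ integral and 2D Toda lattice hierarchy. \emph{Nuclear Phys. B}, 634, 2002.
\bibitem{ZZ} P. Zinn-Justin and J.-B. Zuber. On some integrals over the $U(N)$ unitary group and their large $N$ limit. \emph{J. Phys. A}, 36, 2003.
\end{thebibliography}

\end{document}
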